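\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}

\title{Area-minimizing surfaces and null lines in asymptotically flat spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In an asymptotically flat three-manifold of mass $m>0$, a surface that is area-minimizing in a ball of radius $\rho$ keeps distance $(2m-o(1))\log\rho$ from the center. We show this, with the sharp constant, under no assumption on the sign of the curvature. We also prove a Lorentzian counterpart. A null complete spacetime with an asymptotically flat Cauchy surface and the dominant energy condition is Minkowski space if it contains a null line or, more generally, two observers one of whom can never signal to the other. Nothing is assumed about null infinity.
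\end{abstract}

\maketitle

\section{Introduction}

An \emph{initial data set} $(M,g,k)$ consists of a connected orientable Riemannian three-manifold and a symmetric two-tensor. Its energy and momentum densities are
\[
\mu=\tfrac12\big(R+(\tr k)^2-|k|^2\big)\qquad\text{and}\qquad J=\dv\big(k-(\tr k)g\big).
\]
An \emph{asymptotically flat end} is a closed subset of $M$ on which $\mu$ and $J$ are integrable, together with a chart onto $\{x\in\R^3:|x|\ge1\}$ in which $h_{ij}=g_{ij}-\delta_{ij}$ and $k$ satisfy
\begin{equation}\label{eq:AF}
|h|+|x|\,|\partial h|+|x|^2|\partial^2h|+|x|\,|k|+|x|^2|\partial k|=O(|x|^{-p})
\end{equation}
for some $p>1/2$. We call the data \emph{asymptotically flat} if $M$ has no boundary and the complement of such an end is relatively compact. We add the words \emph{in the H\"older sense} if $h\in C^{2,\alpha}_{-p}$ and $k\in C^{1,\alpha}_{-1-p}$ for some $\alpha>0$. We write $S_\rho$ for the coordinate sphere of radius $\rho$ and $B_\rho$ for the open part of $M$ inside it. The energy and momentum of the end are
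\[
E=\lim_{\rho\to\infty}\frac1{16\pi}\int_{S_\rho}(\partial_ih_{ij}-\partial_jh_{ii})\frac{x^j}{\rho},\qquad
P_i=\lim_{\rho\to\infty}\frac1{8\pi}\int_{S_\rho}\big(k_{ij}-(\tr k)g_{ij}\big)\frac{x^j}{\rho}.
\]
A Riemannian manifold is regarded as initial data with $k=0$, and its \emph{mass} is $m=E$.

\begin{theorem}[Positive mass theorem \cite{SY79,SY81,Witten,BC,HL,HZ}]\label{thm:PMT}
Let $(M,g,k)$ be asymptotically flat in the H\"older sense with $\mu\ge|J|$. Then $E\ge|P|$. If $E=|P|$, then $M$ is diffeomorphic to $\R^3$ and $(M,g,k)$ is a spacelike hypersurface of Minkowski space.
\end{theorem}

The equality case is stated here in the form due to S.~Hirsch and Y.~Zhang \cite{HZ}. The minimal surface proof of the case $k=0$ led R.~Schoen to conjecture the following result.

\begin{theorem}[O.~Chodosh and M.~Eichmair \cite{CE,CCE}]\label{thm:CE}
If an asymptotically flat three-manifold with non-negative scalar curvature contains an unbounded area-minimizing boundary, then it is flat $\R^3$.
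\end{theorem}

The proof in \cite{CE} uses the sign of the scalar curvature throughout, and it gives no rate at which solutions of large Plateau problems leave the center. Our first theorem shows that only the mass matters, and it determines the rate. Fix $o\in M$ and let
\[
\mathcal D(\rho)=\inf\big\{\dist_g(o,\Sigma):\ \Sigma\text{ is a non-empty area-minimizing boundary in }B_\rho\big\}.
\]
Our conventions for such boundaries are given in Section \ref{sec:tools}.

\begin{theorem}\label{thm:A}
Let $(M,g)$ be an asymptotically flat three-manifold of mass $m$. Then
\[
\lim_{\rho\to\infty}\frac{\mathcal D(\rho)}{\log\rho}=2\max\{m,0\}.
\]
If $m>0$, there is no unbounded area-minimizing boundary in $(M,g)$. If $m<0$, every plane through the origin is the blow-down of one.
\end{theorem}

Like G.~Huisken's isoperimetric mass \cite{Huisken}, the limit involves no derivatives of the metric. The non-existence statement uses only the end, so it persists when $M$ has boundary or further ends of any kind. Together with the Riemannian positive mass theorem, it gives a new proof of Theorem \ref{thm:CE}. Together with Theorem \ref{thm:PMT}, it extends Schoen's conjecture to general initial data, whose scalar curvature need not have a sign.

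\begin{corollary}\label{cor:DEC}
Let $(M,g,k)$ be asymptotically flat in the H\"older sense with $\mu\ge|J|$. If $(M,g)$ contains an unbounded area-minimizing boundary, then $(M,g,k)$ is a spacelike hypersurface of Minkowski space.
\end{corollary}

We now turn to spacetimes. By this we mean connected, time-oriented, four-dimensional Lorentzian manifolds. The \emph{dominant energy condition} requires that the Einstein tensor be non-negative on pairs of future causal vectors. It implies the \emph{null energy condition}, that $\operatorname{Ric}(V,V)\ge0$ for null $V$. Cauchy surfaces are smooth and spacelike, and carry their induced data. A \emph{null line} is an inextendible null geodesic no two points of which are joined by a timelike curve.

Null lines play the role of area-minimizing planes in the causal approach to the positive mass theorem of R.~Penrose, R.~Sorkin, and E.~Woolgar \cite{PSW}; see also \cite{CG}. G.~Galloway has shown that, under null completeness and the null energy condition, a null line lies in a totally geodesic null hypersurface. He deduced the following rigidity theorem.

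\begin{theorem}[G.~Galloway \cite{Galloway}]
An asymptotically simple vacuum spacetime that contains a null line is Minkowski space.
\end{theorem}

Asymptotic simplicity includes null completeness and the existence of a smooth conformal boundary. Our second theorem allows matter and imposes decay on a single Cauchy surface only. Its conclusion is also stronger.

\begin{theorem}\label{thm:B}
Let $N$ be a null geodesically complete spacetime that satisfies the dominant energy condition and has a Cauchy surface that is asymptotically flat in the H\"older sense. Suppose that $N$ is not isometric to Minkowski space. Then every past-inextendible causal curve can be joined to every future-inextendible causal curve by a future-directed timelike curve. In particular, $N$ contains no null line.
\end{theorem}

In Minkowski space, two observers who accelerate uniformly in opposite directions are out of causal contact forever. R.~Penrose \cite{Penrose80} observed that this cannot happen in the exterior of a Schwarzschild solution of positive mass, and this feature is now called the \emph{Penrose property} \cite{CD}. It comes from the logarithmic delay of light that passes the mass. Theorem \ref{thm:B} says that Minkowski space is the only exception. One cannot see this by comparison with Schwarzschild: A.~Carlotto and R.~Schoen \cite{CS} have constructed vacuum data of positive mass that are exactly flat on a half-space.

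Theorem \ref{thm:B} is a consequence of a more general result that allows black holes and needs only the null energy condition. Let $M\subset N$ be a Cauchy surface with an asymptotically flat end. We say that a future-inextendible causal curve $\eta$ is \emph{future exterior} if
\begin{enumerate}[(a)]
\item $I^-(\eta)$ contains points that lie arbitrarily far out in the end;
\item every future-inextendible null geodesic in the closure of $I^-(\eta)$ is future complete.
\end{enumerate}
Condition (b) is a form of cosmic censorship for the observer $\eta$. \emph{Past exterior} curves are defined by reversing time.

\begin{theorem}\label{thm:C}
Let $N$ be a spacetime that satisfies the null energy condition and has a Cauchy surface $M$ with an asymptotically flat end on which $E>|P|$. If $\eta^+$ is future exterior and $\eta^-$ is past exterior, then
\[
I^-(\eta^+)\cap I^+(\eta^-)\cap M\neq\emptyset .
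\]
\end{theorem}

The horizon generators of the Kruskal spacetime show that (a) cannot be omitted.

S.~Gao and R.~Wald \cite{GW} proved that the fastest signals between distant events avoid any given compact set, assuming null completeness, the null energy condition, and the null generic condition. In our setting the generic condition is not needed.

\begin{corollary}\label{cor:GW}
Let $N$ be as in Theorem \ref{thm:B}, and not isometric to Minkowski space. For every compact $K\subset N$ there is a compact $K'\subset N$ such that no achronal null geodesic segment with both endpoints outside $K'$ meets $K$.
\end{corollary}

We mention some related work. For Schwarzschild asymptotics, even stable unbounded minimal surfaces are ruled out by the results of \cite{Carlotto,CCE}, when the scalar curvature is non-negative and the mass is positive. The examples in \cite{CS} show that this fails for general asymptotics. Unbounded area-minimizing hypersurfaces exist in higher dimensions even when the mass is positive. Substitutes for Theorem \ref{thm:CE} in that setting have been obtained by M.~Eichmair and T.~Koerber \cite{EK} and by S.~He, Y.~Shi, and H.~Yu \cite{HSY}. Likewise, P.~Cameron and M.~Dunajski \cite{CD} have shown that the Penrose property fails for the Schwarzschild solution in higher dimensions. The restriction on the dimension in our theorems is therefore essential.

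Both proofs rest on one identity. The total null expansions of two parallel planes, one on either side of the center, differ by approximately $8\pi(E+\langle P,\nu\rangle)$, where $\nu$ is their normal. We cannot tell in advance how this amount is shared between the two sides, and all our arguments treat the two sides together. The identity produces logarithmic barriers. For Theorem \ref{thm:C}, we first place an almost area-minimizing surface between the past of one observer and the future of the other. This surface is asymptotic to a plane, and it tells us where to put the barriers.

\section{Tools}\label{sec:tools}

Fix an asymptotically flat end. We may assume that $p<1$, and we fix $q\in(1/2,p)$. Let $r_0>2$ be such that $S_r$ is strictly convex for all $r\ge r_0$. We write $x=(y,z)\in\R^2\times\R$ and sum the indices $a,b$ over $\{1,2\}$. Derivatives of functions of $y$ are Euclidean. We extend $g$ and $k$ smoothly from $\{|x|\ge r_0\}$ to $\R^3$, with $g$ a Riemannian metric. Formulas on all of $\R^3$ refer to this extension. All estimates are uniform under rotations of the chart.

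The null expansion of a surface with unit normal $\nu$ is $\theta=H+\tr k-k(\nu,\nu)$, where $H$ is the tangential divergence of $\nu$. Let $\theta(u)$ denote the null expansion of the graph $\{z=u(y)\}$ with respect to the upward normal. With $\phi=z-u(y)$,
\[
\theta(u)=(g^{ij}-\nu^i\nu^j)\Big(|d\phi|_g^{-1}\big(\partial_i\partial_j\phi-\Gamma_{ij}^l\partial_l\phi\big)+k_{ij}\Big).
\]
Hence, where $|\nabla u|\le1$,
\begin{equation}\label{eq:theta}
\theta(u)=-\Delta u+\ell(y,u)+O\Big((|h|+|\nabla u|^2)|\nabla^2u|+(|\partial h|+|k|)(|h|+|\nabla u|)\Big),
\end{equation}
with
\[
\ell=\tfrac12\partial_3h_{aa}-\partial_ah_{a3}+k_{aa}.
\]
Consider the vector field on $\R^3$ with components
\[
Z_j=\tfrac12(\partial_ih_{ij}-\partial_jh_{ii})+k_{3j}-k_{ii}\delta_{3j}.
\]
Its Euclidean divergence is $\mu+J_3+O(|x|^{-2-2p})$ in the end, which is integrable. By the definition of $E$ and $P$,
\begin{equation}\label{eq:total}
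\int_{\R^3}\dv Z=8\pi(E+P_3).
\end{equation}

\begin{lemma}\label{lem:flux}
For $t'<t$ and $R\ge1$ we have
\[
\int_{|y|<R}\big(\ell(y,t)-\ell(y,t')\big)\,dy=-\int_{\{|y|<R,\ t'<z<t\}}\dv Z+O\big((t-t')R^{-p}\big).
\]
The same formula holds with $\ell+\partial_ah_{a3}$ in place of $\ell$.
\end{lemma}

\begin{proof}
Note that $\ell=-Z_3-\frac12\partial_ah_{a3}$. Apply the divergence theorem to $Z$ on the cylinder and to $h_{a3}(\cdot,t)-h_{a3}(\cdot,t')$ on the disk. By \eqref{eq:AF}, both terms on $\{|y|=R\}$ are $O((t-t')R^{-p})$.
\end{proof}

The next lemma provides our barriers. It is proved in Appendix \ref{app:barriers}. We write $\sigma=(t^2+|y|^2)^{1/2}$ and $\log^+=\max\{\log,0\}$. H\"older seminorms $[\,\cdot\,]$ in this lemma are taken on the disk of radius $\sigma/2$ around $y$.

\begin{lemma}\label{lem:barriers}
Let $0<|\tau|\le1$. There are smooth functions $U_t:\R^2\to\R$ for $|t|\ge1$, depending continuously on $t$, with $U_t(0)=t$ and the following properties.
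\begin{enumerate}[(i)]
\item For $\beta\in(0,1)$ there is a constant $C$, independent of $t$ and $\tau$, such that
\[
|U_t-t|+\sigma|\nabla U_t|+\sigma^2|\nabla^2U_t|+\sigma^{2+\beta}[\nabla^2U_t]_\beta\le C\sigma^{1-q}.
\]
\item For $1\le|t'|\le|t|$ we have, uniformly on $\R^2$,
\[
U_t-U_{t'}=t-t'+c(t,t')\log^+(|y|/|t|)+O(|t|^{1-q}).
\]
As $|t'|\to\infty$, uniformly in $t$,
\[
c(t,t')=\begin{cases}o(1)&\text{if }tt'>0,\\ \sgn(t)\big(2\tau-4(E+P_3)\big)+o(1)&\text{if }tt'<0.\end{cases}
\]
\item Let $K\ge0$ and let $|t|$ be large in terms of $K$ and $\tau$. Suppose that $\varphi$ is harmonic and $C^2$ on a closed disk centered at the origin, with $\varphi(0)=0$ and $|\nabla\varphi|+\sigma|\nabla^2\varphi|\le K\sigma^{-q}$. Then the graph of $U_t+\varphi$ lies in $\{|x|\ge\sigma/2\}$, and $\tau\,t\,\theta(U_t+\varphi)<0$.
\end{enumerate}
\end{lemma}

We work with sets $F$ of locally finite perimeter \cite{Maggi}, identified up to null sets, and let $\partial F$ be the support of the perimeter measure. We say that $\partial F$ is \emph{area-minimizing} in an open set $\Omega$ if $\Per(F;O)\le\Per(G;O)$ whenever $F\triangle G\Subset O\Subset\Omega$. When $\Omega$ lies in the end, we say that $F$ is \emph{$\Lambda$-minimizing} in $\Omega$ if, for all such $G$ and $O$,
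\[
\Per(F;O)\le\Per(G;O)+\Lambda\int_{F\triangle G}|x|^{-1-p}\,dv_g .
\]

The following lemma is proved in Appendix \ref{app:planar}. For complete minimal surfaces, a similar decay estimate is contained in \cite[Section 2]{EK}. We need a version that is uniform on finite annuli and allows $\Lambda>0$.

\begin{lemma}\label{lem:planar}
Given $\Lambda\ge0$ and $\alpha\in(0,1)$, there is $C>r_0$ with the following property. Let $D\ge r_0$ and $CD\le\rho\le\infty$, and let $F$ be $\Lambda$-minimizing in $\{r_0<|x|<\rho\}$. Suppose that $\partial F$ meets $S_r$ for all $r\in(D,\rho)$ and for no $r\in(r_0,D)$. Set
\[
\omega(s)=s^{-q}+(s/\rho)^{1/2}.
\]
After a rotation of the chart, $F$ agrees in $\{C<|x|<\rho/C\}$ with $\{z<w(y)\}$, where $w$ is a $C^{1,\alpha}$ function on $\{|y|<\rho/C\}$ such that
\[
|w(0)|\le D+CD\,\omega(D)+C,\qquad|\nabla w|+|y|^\alpha[\nabla w]_\alpha\le C\,\omega(|y|+D).
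\]
The seminorm is taken on the part of the domain within distance $|y|/2$ of $y$.
\end{lemma}

If $\Lambda=0$ and $\partial F$ meets the annulus, then the hypothesis on spheres holds with
\begin{equation}\label{eq:D}
D=D(F)=\inf\{|x|:x\in\partial F,\ r_0<|x|<\rho\}.
\end{equation}
Indeed, the spheres are strictly convex, so $|x|$ has no local maximum on a minimal surface in the annulus.

Finally, we record a standard form of the maximum principle.

\begin{lemma}\label{lem:wall}
Let $O$ be a smooth domain, $\kappa$ a continuous function, and $x_0\in\partial O$ a point where $H_{\partial O}+\kappa>0$ for the outward normal. Suppose that $G\subset O$ near $x_0$, and that $\Per(G)+\int_G\kappa$ cannot be decreased by removing a subset of $G$ near $x_0$. Then $G$ is empty near $x_0$.
\end{lemma}

\begin{proof}
Let $\phi$ be the signed distance to $\partial O$, positive outside, minus $\dist_g(\cdot,x_0)^4$. The field $X=\nabla\phi/|\nabla\phi|$ satisfies $\dv X+\kappa>0$ near $x_0$. The sets $\overline O\cap\{\phi>-\epsilon\}$ shrink to $x_0$ as $\epsilon\to0$. For almost every small $\epsilon$, the divergence theorem shows that removing $G\cap\{\phi>-\epsilon\}$ lowers the functional by at least $\int_{G\cap\{\phi>-\epsilon\}}(\dv X+\kappa)$. This set is therefore null.
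\end{proof}

\section{Proof of Theorem \ref{thm:A}}

In this section $k=0$. The lower bound involves only the end.

\begin{proposition}\label{prop:lower}
Suppose that $m>0$. Let $\partial F$ be non-empty and area-minimizing in $\{r_0<|x|<\rho\}$, and define $D(F)$ by \eqref{eq:D}. Then $D(F)\ge(2m-o(1))\log\rho$ as $\rho\to\infty$, uniformly in $F$.
\end{proposition}

\begin{proof}
Consider a sequence of such sets with $\rho\to\infty$, and put $L=\log\rho$. We may assume that $D=D(F)\le2mL$. Let $w$ be given by Lemma \ref{lem:planar}, and write $w=t_0+\bar w$ with $t_0=w(0)$. Then
\begin{equation}\label{eq:t0}
|t_0|\le D+o(L).
\end{equation}
Let $R_1=L^4$ and $R_2=\rho/L$. On $\{|y|\le R_1\}$ we have $|\nabla w|\le C(1+|y|)^{-q}$ and $|\bar w|\le C(1+|y|)^{1-q}$. On $\{R_1\le|y|\le R_2\}$ we have $|\nabla w|=o(1)$.

Let $\chi=1$ on $\{|y|\le R_1\}$, let $\chi=0$ on $\{|y|\ge R_2\}$, and let $\chi=\log(R_2/|y|)/\log(R_2/R_1)$ in between. We compare $\partial F$ with the graphs of $w+s\chi$, where $s=O(L)$. Write $\Phi(y,u,\nabla u)\,dy$ for the area element of the graph of $u$ in the extended metric, and set
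\[
\mathcal A(t)=\int_{|y|<R_1}\Phi(y,t+\bar w,\nabla w)\,dy,\qquad
\mathcal B(s)=\int_{R_1<|y|<R_2}\Phi(y,w+s\chi,\nabla w+s\nabla\chi)\,dy.
\]
As a competitor for $F$, take the set obtained by replacing the graph of $w$ with that of $w+s\chi$ outside $B_C$, leaving $F$ unchanged in $B_C$. Here $C$ is the constant of Lemma \ref{lem:planar}. The seam along $S_C$ and the part of the graph of $w$ in $\{|x|\le C\}$ have bounded area. Thus
\begin{equation}\label{eq:compare}
\mathcal A(t_0+s)+\mathcal B(s)\ge\mathcal A(t_0)+\mathcal B(0)-O(1).
\end{equation}

We first expand $\mathcal A$. By \eqref{eq:AF} and the bounds on $w$,
\[
\partial_z\Phi(y,t+\bar w,\nabla w)=\tfrac12\partial_3h_{aa}(y,t)+O\big((1+|t|+|y|)^{-1-p}(1+|y|)^{-q}\big)
\]
for $|y|\le R_1$. Since $p+q>1$, the integral of the error is $O((1+|t|)^{1-p-q})$. Let
\[
b=\int_{|y|<R_1}\tfrac12\partial_3h_{aa}(y,0)\,dy,\qquad m_\pm=\frac1{8\pi}\int_{\{\pm z>0\}}\dv Z .
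\]
By \eqref{eq:total}, $m_++m_-=m$. The second form of Lemma \ref{lem:flux} gives, for $\pm t>0$ and $t=O(L)$,
\[
\big|\mathcal A'(t)-b\pm8\pi m_\pm\big|\le\int_{|x|>|t|}|\dv Z|+C(1+|t|)^{1-p-q}+C|t|R_1^{-p}.
\]
The right side is bounded, and it tends to zero when $|t|\ge\sqrt L$. Integrating, we find a number $b_1$, independent of $t$, such that
\begin{equation}\label{eq:tent}
\mathcal A(t)=\mathcal A(0)+b_1t-4\pi m|t|+o(L)\qquad\text{for }t=O(L).
\end{equation}

We next expand $\mathcal B$. On the annulus, the slope $\xi=\nabla w+s\nabla\chi$ tends to zero uniformly. Hence $\partial^2_\xi\Phi=\operatorname{Id}+o(1)$. Moreover, $\partial_z\partial_\xi\Phi=O(|y|^{-1-p})$ and $\partial_z^2\Phi=O(|y|^{-2-p})$. Therefore
\[
\mathcal B''(s)=(1+o(1))\int|\nabla\chi|^2\,dy+O(R_1^{-p})=\frac{2\pi+o(1)}{L},
\]
and so
\begin{equation}\label{eq:membrane}
\mathcal B(s)=\mathcal B(0)+\mathcal B'(0)s+\pi s^2/L+o(L).
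\end{equation}

Pass to a subsequence with $t_0/L\to\zeta$. Insert \eqref{eq:tent} and \eqref{eq:membrane} into \eqref{eq:compare} with $s=\lambda L$, and divide by $L$. The choices $\lambda=\pm1$ show that $b_1+\mathcal B'(0)$ is bounded, so we may assume that it converges to some $b_2$. We obtain
\begin{equation}\label{eq:limit}
b_2\lambda-4\pi m\big(|\zeta+\lambda|-|\zeta|\big)+\pi\lambda^2\ge0\qquad\text{for all }\lambda\in\R.
\end{equation}
Since $m>0$, small $\lambda$ of either sign rule out $\zeta=0$. By the symmetry of \eqref{eq:limit} we may assume that $\zeta>0$. Small $\lambda$ then force $b_2=4\pi m$. If $\zeta<4m$, the choice $\lambda=-4m$ gives $8\pi m\zeta-16\pi m^2\ge0$. Thus $\zeta\ge2m$ in all cases, and the assertion follows from \eqref{eq:t0}.
\end{proof}

An unbounded boundary that is area-minimizing in the end has $D(F)$ independent of $\rho$ for large $\rho$. So none exists when $m>0$. Corollary \ref{cor:DEC} follows, because the mass of $(M,g)$ is $E$, and $E\le0$ forces $E=|P|$ in Theorem \ref{thm:PMT}.

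Now let $(M,g)$ be as in Theorem \ref{thm:A}, and let $\partial F$ be area-minimizing in $B_\rho$. If $\partial F$ misses some $S_r$ with $r_0<r<\rho$, then it misses $B_r$, since we could otherwise fill or empty $B_r$ and reduce the perimeter. Also, $\dist_g(o,x)=(1+o(1))|x|$ in the end. Proposition \ref{prop:lower} therefore gives
\[
\liminf_{\rho\to\infty}\mathcal D(\rho)/\log\rho\ge2\max\{m,0\}.
\]

We turn to the upper bound. Fix any rotation of the chart and apply Lemma \ref{lem:barriers} with $\tau<0$. For large $d$, put $w_0=\frac12(U_d+U_{-d})$. By (ii), for $|t|\ge d$,
\begin{equation}\label{eq:gap}
\sgn(t)(U_t-w_0)=|t|-\big(2m+|\tau|+o(1)\big)\log^+(|y|/|t|)+O(|t|^{1-q}),
\end{equation}
where $o(1)\to0$ as $d\to\infty$. If $m\ge0$, we take $|\tau|$ small and $d=(2m+2|\tau|)\log\rho$. If $m<0$, we take $|\tau|<2|m|$ and let $d$ be a large constant that does not depend on $\rho$. In both cases, once $\rho$ is large, \eqref{eq:gap} is positive for all $|t|\ge d$ and $|y|\le\rho$.

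Let $F_\rho$ minimize the perimeter in $B_{2\rho}$ among sets that agree with $\{z<w_0(y)\}$ outside $B_\rho$. The compact set $\Sigma_\rho=\partial F_\rho\cap\overline{B_\rho}$ is a smooth minimal surface in $B_\rho$. By Lemma \ref{lem:wall}, applied to $F_\rho$ and to its complement, $\Sigma_\rho$ meets $S_\rho$ only on the graph of $w_0$.

We claim that $\Sigma_\rho$ misses the graph of $U_t$ for every $t\ge d$. This holds for large $t$ by (i). Otherwise, consider the largest $t\ge d$ for which the two meet. They meet inside $B_\rho$ because \eqref{eq:gap} is positive, and $\Sigma_\rho$ lies below the graph near the point of contact. By (iii), the graph has positive mean curvature with respect to its upward normal. This contradicts the maximum principle. In the same way, $\Sigma_\rho$ misses the graph of $U_t$ for every $t\le-d$.

Since $U_t(0)=t$, it follows that $(0,0,d)\notin F_\rho$ and $(0,0,-d)\in F_\rho$. Hence $\Sigma_\rho$ meets $S_d$, and $\mathcal D(\rho)\le(1+o(1))d+O(1)$. As $|\tau|$ can be taken arbitrarily small, this proves the formula for the limit.

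If $m<0$, a subsequence of the sets $F_\rho$ converges as $\rho\to\infty$ to a set whose boundary is area-minimizing in $M$. This boundary meets $S_d$, so it is unbounded by the convexity of the spheres. In the end it lies between the graphs of $U_{-d}$ and $U_d$. By (i), its blow-down is $\{z=0\}$. This completes the proof of Theorem \ref{thm:A}. \qed

\section{Proof of Theorems \ref{thm:B} and \ref{thm:C}}

We use standard causality theory \cite{HE,ONeill}. By \cite{BS}, we may write $N=\R\times M$, where the lines $\R\times\{x\}$ are timelike and each slice is a Cauchy surface, with $M=\{0\}\times M$. The surface $M$ is acausal, and $J^\pm(K)\cap M$ is compact when $K$ is compact. It follows that $J^+(W)$ is closed for every closed $W\subset M$. Let $n$ be the future unit normal of $M$ and $k(X,Y)=\langle\nabla_Xn,Y\rangle$. Then $\theta$ is the expansion along $n+\nu$.

Let $\eta^\pm$ be as in Theorem \ref{thm:C}, and set
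\[
A^+=I^-(\eta^+)\cap M,\qquad A^-=I^+(\eta^-)\cap M.
\]
These sets are open, and they are connected. Indeed, for $e\in I^+(M)$, each point of $I^-(e)\cap M$ is joined to $e$ by a timelike curve whose projection to $M$ stays in $I^-(e)$. So $I^-(e)\cap M$ is connected, and $A^+$ is an increasing union of such sets. By (a), we may increase $r_0$ so that both $A^+$ and $A^-$ meet $S_r$ for every $r\ge r_0$.

The following lemma adapts the classical proof that trapped surfaces are invisible from infinity \cite[Section 9.2]{HE}. The point is that only the part of the boundary seen by $\eta^+$ has to be trapped.

\begin{lemma}\label{lem:trapped}
Let $W\subset M$ be closed, with compact boundary and with bounded intersection with the end. Suppose that $W\cap A^+$ is a smooth domain in $A^+$, and that $\theta\le-\epsilon<0$ on $\partial W\cap A^+$ for the outward normal. Then $W\cap A^+=\emptyset$. The same is true for $A^-$, with $k$ replaced by $-k$.
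\end{lemma}

\begin{proof}
Suppose that $W$ meets $A^+$. Then all sufficiently late points of $\eta^+$ lie in $I^+(W)$. Given $x\in A^+\setminus W$, choose a timelike curve from $x$ to such a point. It starts outside $J^+(W)$, so it crosses $\partial J^+(W)$ at a point $e\in I^-(\eta^+)\cap I^+(M)$.

Since $e\in J^+(W)\setminus I^+(W)$, there is a null geodesic from $\partial W$ to $e$. It lies in $I^-(\eta^+)$, so it starts on $\partial W\cap A^+$. Its initial velocity may be taken to be $V=n+\nu$, where $\nu$ is the outward normal, and it has no focal point before $e$. By the Raychaudhuri equation and the null energy condition, $e=\exp(sV)$ with $s\le2/\epsilon$.

We claim that all points $e$ obtained in this way lie in a compact set $K$. Let $e_j=\exp(s_jV_j)$ be a sequence of them. Since $\partial W$ is compact, we may assume that $V_j\to V$ and $s_j\to s$. If the geodesic with velocity $V$ were not defined on $[0,s]$, it would be future incomplete and contained in the closure of $I^-(\eta^+)$. This is excluded by (b). Thus $e_j\to\exp(sV)$, which proves the claim.

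It follows that $A^+\setminus W$ lies in the compact set $J^-(K)\cap M$. This contradicts (a). The statement for $A^-$ follows by reversing time.
\end{proof}

We use this lemma first to find a surface that separates the two observers. No regularity of $\partial A^\pm$ is needed.

\begin{lemma}\label{lem:separate}
Suppose that $A^+\cap A^-=\emptyset$. There are $\Lambda>0$ and a set $F$ such that, in $\{|x|>2r_0\}$, the set $F$ is $\Lambda$-minimizing, contains $A^-$, and is disjoint from $A^+$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ so that $\kappa=\Lambda|x|^{-1-p}$ exceeds $2|k|_g$ on $\{|x|\ge r_0\}$ and exceeds the mean curvature of $S_r$ for $r_0\le r\le2r_0$. Let $O=\{r<|x|<r'\}$ with $r\in[r_0,2r_0]$. Then $H_{\partial O}+\kappa>0$ on both boundary components. Given a set $F_0$ of finite perimeter near $\overline O$, we call a minimizer of
\[
\Per(G;\overline O)+\int_{G\cap O}\kappa\qquad\text{among all $G$ with}\qquad F_0\subset G\subset F_0\cup O
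\]
a \emph{hull} of $F_0$ in $O$. Hulls exist by the direct method.

We claim that if $F_0$ is disjoint from $A^+$, then so is every hull $G$. By Lemma \ref{lem:wall}, $G$ is empty near each point of $A^+\cap\partial O$. In $A^+\cap O$ the constraints are inactive, so $\partial G$ is smooth there with $H=-\kappa$. Thus $\theta\le-\kappa+2|k|_g$ on $\partial G\cap A^+$, and this bound is negative on the compact set $\overline O$. Lemma \ref{lem:trapped}, applied to the closure of $G\cap A^+$, proves the claim. The same argument applies to $A^-$.

Let $O_\rho=\{r_0<|x|<\rho\}$. Exhaust $A^-$ by smooth compact domains and take their hulls in $O_\rho$. These hulls are disjoint from $A^+$. By comparison with the largest competitor, their perimeter in $O_\rho$ is at most $\area(\partial O_\rho)+\int_{O_\rho}\kappa$. Passing to a limit, we obtain a set of finite perimeter in $O_\rho$ that contains $A^-\cap O_\rho$ and is disjoint from $A^+$. Let $F_\rho$ minimize $\Per(\,\cdot\,;O_\rho)$ among all sets with these two properties. In the rest of the proof, perimeters are taken in $O_\rho$.

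Suppose that $F_\rho\triangle G\Subset O=\{2r_0<|x|<r'\}$ with $r'<\rho$. By the claim, a hull $G^*$ of $F_\rho$ in $O$ is a competitor for $F_\rho$. Moreover, $F_\rho\cup G$ is a competitor for $G^*$. Hence
\[
\Per(F_\rho)\le\Per(G^*)\le\Per(F_\rho\cup G)+\int_{G\setminus F_\rho}\kappa .
\]
The complement of $F_\rho$ is disjoint from $A^-$. Applying the same reasoning to it gives
\[
\Per(F_\rho)\le\Per(F_\rho\cap G)+\int_{F_\rho\setminus G}\kappa .
\]
Add these inequalities and use $\Per(F_\rho\cup G)+\Per(F_\rho\cap G)\le\Per(F_\rho)+\Per(G)$. We find that $F_\rho$ is $\Lambda$-minimizing in $\{2r_0<|x|<\rho\}$. The compactness theorem for such sets yields $F$ as a subsequential limit when $\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $A^+\cap A^-=\emptyset$, and let $F$ be as in Lemma \ref{lem:separate}. Every $S_r$ with $r>2r_0$ meets both $A^+$ and $A^-$, and hence meets $\partial F$. Choose $q'\in(q,p)$ and $\alpha,\beta\in(0,1)$ with $1-\alpha+\beta\le q'-q$. Apply Lemma \ref{lem:planar} with $q'$ in place of $q$, with $2r_0$ in place of $r_0$, and with $\rho=\infty$. After a rotation,
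\begin{equation}\label{eq:sides}
A^+\subset\{z>w(y)\}\quad\text{and}\quad A^-\subset\{z<w(y)\}\qquad\text{in }\{|x|>C\}.
\end{equation}
The function $\vartheta\mapsto w(\rho\cos\vartheta,\rho\sin\vartheta)$ has $C^{1,\alpha}$ norm $O(\rho^{1-q'})$ on the unit circle. Mollify it at scale $1/\rho$. For large $\rho$, this gives a function $w_\rho$ on $\{|y|=\rho\}$ with $|w_\rho-w|\le1$, whose $C^{2,\beta}$ norm as a function of $\vartheta$ is
\[
O(\rho^{1-q'}\rho^{1-\alpha+\beta})=O(\rho^{1-q}).
\]

Fix $\tau\in(0,1]$ with $\tau<E-|P|$, and let $U_t$ be as in Lemma \ref{lem:barriers}. For large $d$ and $\rho\ge d$, let $\varphi^\pm$ be the harmonic function on $\{|y|\le\rho\}$ with boundary values $w_\rho-U_{\pm d}$. By (i) and the Schauder estimates,
\[
|\nabla\varphi^\pm|+\rho\,|\nabla^2\varphi^\pm|\le K\rho^{-q},
\]
where $K$ does not depend on $d$ or $\rho$. Consider the functions
\[
u^\pm=U_{\pm d}+\varphi^\pm-\varphi^\pm(0).
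\]
Since $\sigma\le2\rho$ on the disk, (iii) applies. We may therefore fix $d>4r_0$ so large that $c(d,-d)<0$ and, for all $\rho\ge d$, the graphs of $u^\pm$ lie in $\{|x|\ge d/2\}$ and satisfy
\[
\theta(u^+)<0<\theta(u^-).
\]
By (ii) and the mean value property,
\[
\varphi^+(0)-\varphi^-(0)=-2d-c(d,-d)\log(\rho/d)+O(d^{1-q}),
\]
which tends to $+\infty$ with $\rho$. So for large $\rho$, either $\varphi^+(0)>1$ or $\varphi^-(0)<-1$.

In the first case, $u^+=w_\rho-\varphi^+(0)<w$ on $\{|y|=\rho\}$. Let $W$ be the union of $B_{r_0}$ and
\[
\{(y,z):\ |x|\ge r_0,\ |y|\le\rho,\ -\rho\le z\le u^+(y)\}.
\]
This set contains $S_{r_0}$, so it meets $A^+$. By \eqref{eq:sides}, the lateral and bottom faces of $\partial W$ are disjoint from $A^+$. The top face is compact and has $\theta<0$. This contradicts Lemma \ref{lem:trapped}.

In the second case, $u^->w$ on $\{|y|=\rho\}$. Define $W$ in the same way with $u^-(y)\le z\le\rho$. It meets $A^-$, while its lateral and top faces do not. The bottom face has the downward normal as its outward normal. Its null expansion with respect to $-k$ is therefore $-\theta(u^-)<0$. This again contradicts Lemma \ref{lem:trapped}.
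\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The dominant energy condition gives $\mu\ge|J|$, so $E\ge|P|$ by Theorem \ref{thm:PMT}.

Suppose first that $E=|P|$. Then $M\cong\R^3$ and the data embed in Minkowski space. In particular $\mu=0$, so the Einstein tensor vanishes along $M$. By the conservation theorem \cite[Section 4.3]{HE}, it vanishes on $N$. The Gauss and Codazzi equations now show that the curvature tensor vanishes along $M$. In vacuum, the Bianchi identities form a linear symmetric hyperbolic system for the curvature, so $N$ is flat. Since $N$ is simply connected, it has a parallel frame of four null vector fields. These commute, and they are complete by assumption. Their flows give a covering $\R^4\to N$, which is an isometry for a constant Lorentzian metric. Thus $N$ is Minkowski space, contrary to our hypothesis.

So $E>|P|$. In view of Theorem \ref{thm:C}, it suffices to show that every future-inextendible causal curve $\eta$ satisfies (a). The argument for past-inextendible curves is the same.

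Let $W=\{|x|\ge\rho\}$ with $\rho$ large. The outward normal of $W$ points toward the center, so $\theta<0$ on $\partial W$. By the Raychaudhuri equation and null completeness, $\partial J^+(W)\setminus W$ lies in a compact set, and hence in $(-\infty,T)\times M$ for some $T>0$. The set of $x\in M$ with $(T,x)\in J^+(W)$ is closed and non-empty. It is also open, because no point $(T,x)$ lies on $\partial J^+(W)$. Therefore $[T,\infty)\times M\subset I^+(W)$. The curve $\eta$ enters this region, so $I^-(\eta)$ meets $W$. This proves (a).

Finally, if $\eta$ were a null line, we could take $\eta^+=\eta^-=\eta$ and obtain a timelike curve between two points of $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GW}]
Otherwise there are achronal null geodesic segments through $K$ whose endpoints leave every compact set. Normalize their velocities at points of $K$ with an auxiliary Riemannian metric. A subsequence converges to an inextendible null geodesic. This geodesic is achronal because the chronological relation is open. That contradicts Theorem \ref{thm:B}.
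\end{proof}

\begin{remark}
The logarithmic cut-off in Proposition \ref{prop:lower} goes back to R.~Schoen and S.-T.~Yau \cite{SY79}. Coordinate planes serve as barriers in their work and, for the null expansion, in that of M.~Eichmair, L.-H.~Huang, D.~Lee, and R.~Schoen \cite{EHLS}. In those proofs the data are first perturbed to have special asymptotics. A perturbation could destroy an area-minimizing surface or a null line, so we bend the planes instead. The hulls in Lemma \ref{lem:separate} are surfaces of prescribed mean curvature with an obstacle, in the spirit of the minimizing hulls of G.~Huisken and T.~Ilmanen \cite{HI}. Our two rigidity statements, Corollary \ref{cor:DEC} and Theorem \ref{thm:B}, rely on Theorem \ref{thm:PMT}. Theorems \ref{thm:A} and \ref{thm:C} do not.
\end{remark}

\appendix

\section{}\label{app:planar}

We prove Lemma \ref{lem:planar}. It suffices to treat $\rho<\infty$. The constants do not depend on $\rho$, so the case $\rho=\infty$ follows by passing to a limit. Let $\Sigma=\partial F\cap\{r_0<|x|<\rho\}$.

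We use the regularity and compactness theory of almost minimizing boundaries \cite{Tamanini,Maggi}. The surface $\Sigma$ is $C^{1,\alpha}$, and its weak mean curvature is bounded by $\Lambda|x|^{-1-p}$. A function $u$ that represents $\Sigma$ as a graph of small slope therefore lies in $W^{2,l}_{\rm loc}$ for all $l<\infty$. As in \eqref{eq:theta}, it satisfies
\begin{equation}\label{eq:pde}
\gamma^{ab}\partial_a\partial_bu=O(|x|^{-1-p}),\qquad\gamma^{ab}=\delta^{ab}+O(|x|^{-p}+|\nabla u|^2),
\end{equation}
with continuous coefficients.

\emph{Step 1: blow-downs.} Consider a sequence $(F_j,D_j,\rho_j)$ as in the lemma and scales $s_j\ge2D_j$ with $s_j\to\infty$ and $\rho_j/s_j\to\infty$. Along a subsequence, $D_j/s_j\to\delta\in[0,1/2]$ and $s_j^{-1}F_j$ converges to a set with area-minimizing boundary in Euclidean $\R^3\setminus\{0\}$. Comparison with spheres shows that its perimeter in the ball of radius $r$ is $O(r^2)$. Hence the boundary is area-minimizing across the origin, and it is empty or a plane. The boundaries converge locally in Hausdorff distance away from the origin. By the hypothesis on spheres, the limit is a plane at distance $\delta$ from the origin. By the regularity theorem, $s_j^{-1}\Sigma_j$ converges to this plane as a single $C^1$ graph, locally in $\R^3\setminus\{0\}$.

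\emph{Step 2: decay of flatness.} For $s\in[2D,\rho/8]$, let $\Sigma(s)=\Sigma\cap\{s/4\le|x|\le4s\}$ and
\[
\epsilon(s)=s^{-1}\min_\Pi\ \sup_{x\in\Sigma(s)}\dist(x,\Pi).
\]
The minimum is taken over affine planes and the distance is Euclidean. Let $\Pi(s)$ be a minimizing plane. Note that $\epsilon\le4$, and that $\Sigma(2D)$ contains all of $\Sigma\cap\{|x|\le8D\}$. We claim that
\begin{equation}\label{eq:flat}
\epsilon(s)\le C\,\omega(s).
\end{equation}

If not, there is a sequence of examples with $\sup(\epsilon/\omega)\to\infty$. In each, choose $s_j$ where $\epsilon/\omega$ is at least half of its supremum, and put $\epsilon_j=\epsilon(s_j)$. Then $\omega(s_j)\to0$, so Step 1 applies and $\epsilon_j\to0$. Moreover, $s_j^{-p}=o(\epsilon_j)$, and
\begin{equation}\label{eq:twosided}
\epsilon(\lambda s_j)\le2\epsilon_j\max\{\lambda^{-q},\lambda^{1/2}\}\qquad\text{whenever }\lambda s_j\in[2D_j,\rho_j/8].
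\end{equation}
Write $s_j^{-1}\Sigma_j$ as the graph of $u_j$ over $s_j^{-1}\Pi(s_j)$, with coordinates $y$ centered at the foot of the origin. The domains of the $u_j$ exhaust $\R^2\setminus\{0\}$ if $\delta=0$, and they exhaust $\R^2$ if $\delta>0$.

The pieces $\Sigma(s)$ at consecutive dyadic scales overlap. So, after rescaling, the planes at scales $\lambda s_j$ and $2\lambda s_j$ differ in slope by at most $C\epsilon_j\max\{\lambda^{-q},\lambda^{1/2}\}$, and in height at $y=0$ by at most $C\lambda$ times this amount. Summing over dyadic scales and using $q<1$, we obtain
\[
|u_j(y)|\le C\epsilon_j(1+|y|^{3/2})
\]
on each compact subset of the limit domain, for large $j$, with $C$ independent of the subset. When $\delta>0$, the bound near $y=0$ comes from \eqref{eq:twosided} at the scale $2D_j$.

By \eqref{eq:pde} and the interior $W^{2,l}$ estimates \cite[Theorem 9.11]{GT}, a subsequence of $u_j/\epsilon_j$ converges locally uniformly to a harmonic function $v$ with $|v|\le C(1+|y|^{3/2})$. A singularity at the origin is removable, so $v$ is affine. Then $\Sigma_j(s_j)$ lies within $o(\epsilon_j)s_j$ of a plane. This contradicts the definition of $\epsilon_j$ and proves \eqref{eq:flat}.

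\emph{Step 3: a single graph.} By Step 1, there is $C_0$ with the following property. If
\[
\max\{2D,C_0\}\le s\le\rho/C_0,
\]
then $\Sigma\cap\{s/3\le|x|\le3s\}$ is a graph of small slope over $\Pi(s)$, and $F$ lies on one side of it. By \eqref{eq:pde}, \eqref{eq:flat}, and the $W^{2,l}$ estimates, the slope and its scale-invariant $C^\alpha$ seminorm are at most $C\omega(s)$. Orient the planes by the normal that points out of $F$. The normals of $\Pi(s)$ and $\Pi(2s)$ differ by at most $C\omega(s)$.

Let $s_*$ be the scale in this range that is closest to the solution of $s^{-q}=(s/\rho)^{1/2}$. Rotate the chart so that the normal of $\Pi(s_*)$ is vertical. The sum of $\omega$ over the dyadic scales between $s$ and $s_*$ is at most $C\omega(s)$. After increasing $C_0$, the pieces therefore fit together into a single graph with the asserted bounds on $\nabla w$.

If $2D\ge C_0$, this graph covers the center. It contains a point with $|x|=D$, so $|w(0)|\le D+CD\omega(D)$. If $2D<C_0$, we extend $w$ over the remaining disk, whose radius is bounded, with bounded $C^{1,\alpha}$ norm. This proves the lemma. \qed

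\section{}\label{app:barriers}

We prove Lemma \ref{lem:barriers}. For $|t|\ge1$, set
\[
\psi_t=(2q-1)|t|^{2q-1}\sigma^{-1-2q},\qquad f_t=\ell(\cdot,t)+\tau\sgn(t)\,\psi_t .
\]
Since $q>1/2$, the function $\psi_t$ is integrable, with $\int_{\R^2}\psi_t=2\pi$. Since $q<1$, we have $|f_t|+\sigma|\nabla f_t|\le C\sigma^{-1-q}$. Define
\[
U_t(y)=t+\frac1{2\pi}\int_{\R^2}\big(\log|y-y'|-\log|y'|\big)f_t(y')\,dy'.
\]
The integral converges and depends continuously on $t$. We have $U_t(0)=t$ and $\Delta U_t=f_t$. Moreover,
\[
|\nabla U_t(y)|\le C\int_{\R^2}|y-y'|^{-1}\sigma(y')^{-1-q}\,dy'\le C\sigma(y)^{-q}.
\]
Integration along rays and the interior Schauder estimates give (i).

Let $1\le|t'|\le|t|$. By \eqref{eq:AF}, the difference $\ell(y,t)-\ell(y,t')$ is bounded both by $C|y|^{-1-q}$ and by $C|t||y|^{-2-q}$. Writing $y=|t|Y$, we obtain
\[
|f_t-f_{t'}|\le C|t|^{-1-q}\min\{|Y|^{-1-q},|Y|^{-1-2q}\}.
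\]
The integral
\[
\int_{\R^2}\Big|\log|Y-Y'|-\log|Y'|-\log^+|Y|\Big|\,\min\{|Y'|^{-1-q},|Y'|^{-1-2q}\}\,dY'
\]
is bounded independently of $Y$. This proves the expansion in (ii), with
\[
c(t,t')=\frac1{2\pi}\int_{\R^2}(f_t-f_{t'}).
\]
Letting $R\to\infty$ in Lemma \ref{lem:flux}, we find that
\[
c(t,t')=-\frac1{2\pi}\int_{t'}^t\int_{\R^2}\dv Z\,dy\,dz+\tau(\sgn t-\sgn t').
\]
The limits in (ii) follow from \eqref{eq:total} and the integrability of $\dv Z$.

Finally, let $u=U_t+\varphi$ be as in (iii). Then
\[
|u-t|+\sigma|\nabla u|+\sigma^2|\nabla^2u|\le C_K\sigma^{1-q}.
\]
For large $|t|$, the vertical segment from $(y,t)$ to $(y,u(y))$ therefore lies in $\{|x|\ge\sigma/2\}$. It follows that $\ell(y,u)-\ell(y,t)=O(\sigma^{-1-2q})$, and the error term in \eqref{eq:theta} is of the same order. Since $\Delta u=f_t$,
\[
\theta(u)=-\tau\sgn(t)\,\psi_t+O(\sigma^{-1-2q})=-\big(\tau\sgn(t)+O(|t|^{1-2q})\big)\psi_t,
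\]
with constants that depend on $K$. Because $q>1/2$, this proves (iii). \qed

\end{document}
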